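\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\fH{\mathfrak{H}}
\def\eps{\varepsilon}

\begin{document}

\title{Wave fronts in random media with long-range correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the first arrival time of a wave in a stationary and isotropic random medium whose covariance decays like $|x|^{\alpha-1}$, with $0<\alpha<1$. The medium is fixed, its fluctuations need not be weak, the dimension is any $d\ge2$, and no paraxial or straight ray approximation is made. We prove that at long range $L$ the first arrival time has Gaussian fluctuations of order $L^{(1+\alpha)/2}$, which converge to a fractional Brownian motion. The rays deviate from straight lines by distances of the exact order $L^{3/(4-\alpha)}$, and the mean arrival time exceeds its linear asymptote by an amount of the exact order $L^{(2+\alpha)/(4-\alpha)}$. The mean square distortion of the front at offset $u$ is of order $\min\{Lu^\alpha,u^{2(2+\alpha)/3}\}$, so it stops growing with range once the rays wander by more than $u$. These results give the limit law and the exact exponents of an undirected model of first-passage percolation, in which the Kardar--Parisi--Zhang relation between the variance and wandering exponents fails. The proofs rest on a concentration inequality for the change of the travel time under a rigid motion.
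\end{abstract}

\begin{keywords}
Wave front, travel time, long-range correlations, first-passage percolation, fractional Brownian motion.
\end{keywords}

\begin{AMS}
35R60, 60K35, 60F17, 78A48.
\end{AMS}

\section{Introduction}
The front of a wave emitted by an impulsive source reaches each point at the time given by Fermat's principle, the least travel time over all paths from the source. This first arrival time is the basic datum of seismic and acoustic tomography. Its variation across an aperture is the wave front distortion that imaging systems try to compensate. When the wave speed is random, it defines a continuum model of first-passage percolation \cite{ADH,LW}.

We consider a medium in $\RR^d$, $d\ge2$, whose slowness (inverse wave speed) is
\begin{equation}
n(x)=F(g(x)),\qquad 0<n_-\le F\le n_+,\qquad 0<F'\le C,
\label{eq:n}
\end{equation}
with $F$ smooth. Here $g$ is a centered, stationary Gaussian field with covariance
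\begin{equation}
\EE[g(x)g(y)]=\int_{\RR^d}e^{i\kappa\cdot(x-y)}S(\kappa)\,d\kappa,\qquad
S(\kappa)=|\kappa|^{1-\alpha-d}s(|\kappa|),
\label{eq:S}
\end{equation}
and $0<\alpha<1$. The cutoff $s\ge0$ is bounded, decays faster than any power, is continuous at $0$, and has $s(0)>0$. If $d=3$ and $s$ is a multiple of an indicator function, \eqref{eq:S} is the spectrum with infinite outer scale used by Borcea, Garnier and S{\o}lna \cite{BGS} for a cloudy atmosphere. The covariance then decays like $|x|^{\alpha-1}$ and is not integrable.

It was shown in \cite{BGS} that such a medium randomizes a beam on two scales. The travel time along the axis converges to a fractional Brownian motion, as in the earlier works \cite{BKR,MS}. The wave observed in the frame of this random time solves an It\^o--Schr\"odinger equation. In that analysis the fluctuations become weaker as the range grows, and the travel time is measured on a straight line. In a fixed medium the straight line does not give the first arrival. Rays bend toward the fast regions and gain a time proportional to the range \cite{RMS}, which is much more than the fluctuations one wants to describe. This raises two questions: does the fractional Brownian law hold for the true front, and what does the front look like once that random delay is removed?

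We prove the law, and we find the exact size of what remains. The answers involve the exponents
\begin{equation}
H=\frac{1+\alpha}{2},\qquad \xi=\frac{3}{4-\alpha},\qquad \chi=2\xi-1=\frac{1+\alpha\xi}{2}=\frac{2+\alpha}{4-\alpha},
\label{eq:exp}
\end{equation}
which satisfy $1/2<\chi<H<1$ and $\chi<\xi<1$. Let $T(x,y)$ be the first arrival time.
\begin{enumerate}
\item There are constants $\tau,\lambda,\eps>0$ such that, almost surely,
\[
T(0,x)=\tau|x|+\lambda\int_{[0,x]}g+O(|x|^{H-\eps})\qquad\mbox{as }|x|\to\infty .
\]
The fluctuations along a line converge to a fractional Brownian motion with Hurst index $H$ (Theorem \ref{thm:time}).
\item A ray of range $L$ deviates from its chord by a distance of order $L^\xi$ (Theorems \ref{thm:upper} and \ref{thm:lower}).
\item The arrival times at two points at range $L$ and offset $u$ differ, in mean square, by an amount of order $\min\{Lu^\alpha,u^{2\chi/\xi}\}$ (Theorem \ref{thm:front}).
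\item The mean arrival time exceeds $\tau L$ by an amount of order $L^\chi$ (Theorem \ref{thm:mean}).
\end{enumerate}
In items 2--4 the upper and lower bounds match up to constants.

For media with short-range correlations, such questions are the central problems of first-passage percolation \cite{ADH}. The basic estimates there are variance and concentration bounds \cite{Kes}, rates of convergence of the mean \cite{Alex}, and the bound $3/4$ on the wandering exponent of isotropic models \cite{HN}. The Kardar--Parisi--Zhang (KPZ) relation between the exponents is studied in \cite{Chat,BSS}. For correlated disorder, exponents of the form \eqref{eq:exp} were predicted for directed paths in \cite{MHKZ}. Lacoin proved lower bounds on the wandering of directed polymers \cite{Lac1}, and upper and lower bounds for Brownian motion among large Poissonian traps, which match for some parameters \cite{Lac2}.

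The closest earlier result is due to Dembin, Elboim and Peled \cite{DEP}. They consider graphs that minimize a quadratic elastic energy plus a potential made of independent fractional Brownian fields, one in each transverse slice. For curves and Hurst parameter $\alpha/2$ they obtain the exponents $\xi$ and $\chi$. Their model is directed, and its disorder is invariant under separate shifts of the slices. Fermat's problem has only the rigid motions as symmetries, and its medium is strongly correlated along the path. Moreover, the differences of order $L^\chi$ that select the ray are hidden under fluctuations of the larger order $L^H$. To our knowledge, none of the four statements above was known for it.

The new ingredient is Proposition \ref{prop:key}, which controls these differences without any information on the rays beyond their regularity. Its proof applies the Maurey--Pisier argument \cite{Pis} along a special path of Gaussian fields. We combine it with ideas that are classical in first-passage percolation: the use of curvature and dyadic subdivision to confine rays \cite{NP,HN}, and lower bounds from Gaussian shifts \cite{WA,Lac1}. The limit law is a version of Taqqu's reduction principle \cite{Taq}.

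Section \ref{sec:form} sets up the problem. Section \ref{sec:asym} contains the concentration inequality, the limit law and the upper bound on the wandering. In section \ref{sec:app} we apply these to the shape of the front and obtain the lower bounds. Section \ref{sec:comp} compares the results with the paraxial theory, and section \ref{sec:sum} is a summary. Three proofs are deferred to the appendices.

\section{Mathematical formulation}
\label{sec:form}
The constants $c,C>0$ depend only on $d,\alpha,s,F$ and on any parameter shown as a subscript. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, $B(a,r)$ for a closed ball, $e$ for a fixed unit vector, and $\Lambda=n_+/n_-$.

\subsection{The first arrival time and the rays}
The first arrival time is
\begin{equation}
T(x,y)=\min_\gamma\int_\gamma F(g)\,|dx|,
\label{eq:T}
\end{equation}
where $\gamma$ runs over the rectifiable curves from $x$ to $y$. The causal Green's function of $n^2\partial_t^2-\Delta$ with source at $x$ vanishes at $y$ before this time, by finite speed of propagation. It is singular at this time, by propagation of singularities. We call the minimizers in \eqref{eq:T} \emph{rays}, and we do not need them to be unique.

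The function $T$ is a metric with $n_-|x-y|\le T(x,y)\le n_+|x-y|$, so a ray has length at most $\Lambda|x-y|$. Replacing the part of a ray between its first and last visits to a ball by a segment shows that
\begin{equation}
\mbox{length}\big(\gamma\cap B(a,r)\big)\le2\Lambda r\qquad\mbox{for all }a,r .
\label{eq:reg}
\end{equation}
Curves with this property will be called \emph{regular}.

We write $T[v]$ for the travel time when $g$ is replaced by a continuous function $v$. For fixed endpoints, choose a ray $\gamma[v]$ as a Borel function of $v$, and let $\nu[v]$ be the measure $F'(v)|dx|$ on it. If $v_\theta$ is a $C^1$ family of fields, then $T[v_\theta]$ is locally Lipschitz in $\theta$, and
\begin{equation}
\frac{d}{d\theta}T[v_\theta]=\int\dot v_\theta\,d\nu[v_\theta]\qquad\mbox{for almost every }\theta .
\label{eq:der}
\end{equation}
Indeed, the time along the frozen curve $\gamma[v_\theta]$ is a differentiable upper bound that touches $T$ at $\theta$. Both \eqref{eq:reg} and \eqref{eq:der} remain true when the curves in \eqref{eq:T} are confined to a closed convex set.

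\subsection{Statistics of the random fluctuations}
Let $\fH$ be the real Hilbert space of $f\in L^2(S\,d\kappa)$ with $f(-\kappa)=\overline{f(\kappa)}$, and let $W$ be an isonormal Gaussian process on $\fH$. We realize the field as $g(x)=W(k_x)$, where $k_x(\kappa)=e^{i\kappa\cdot x}$. It has smooth samples. For a finite signed measure $\nu$, the variance of $\int g\,d\nu$ is $\|k_\nu\|^2$, where $k_\nu=\int k_x\,d\nu(x)$.

For $r\in2^{\mathbb Z}$, let $\Pi_r$ be the projection on the shell $1/r\le|\kappa|<2/r$, and let $r^d\sigma_r^2$ be the supremum of $S$ on this shell. Then $\sigma_r^2\le C\min\{r^{\alpha-1},r\}$. Fix a smooth $\vartheta$, supported in $B(0,1)$, with $|\hat\vartheta|\ge1$ on $B(0,2)$, and put $\vartheta_r=r^{-d}\vartheta(\cdot/r)$. Plancherel's identity gives
\begin{equation}
\|\Pi_rk_\nu\|^2\le Cr^d\sigma_r^2\|\vartheta_r*\nu\|_{L^1}\|\vartheta_r*\nu\|_{L^\infty}
\le C\sigma_r^2\,|\nu|(\RR^d)\sup_a|\nu|(B(a,r)).
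\label{eq:en}
\end{equation}
If $\nu$ has a bounded density on a regular curve of length $O(L)$, then
\begin{equation}
\|\Pi_rk_\nu\|^2\le Cr^{\alpha-1}L\min\{r,L\}.
\label{eq:en2}
\end{equation}

The Cameron--Martin functions are $h(x)=\langle k_x,f_h\rangle$ with $f_h\in\fH$, and their norm is $\|h\|_*=\|f_h\|$. If $h$ is a real Schwartz function whose Fourier transform is supported in $B(0,\rho)$, with $\rho$ small enough, then by \eqref{eq:S}
\begin{equation}
\|h\|_*^2\le C\rho^{d-1+\alpha}\|h\|_{L^2}^2 .
\label{eq:CM}
\end{equation}
We use three standard facts \cite{Bog,Ver}.

(G1) \emph{Concentration.} If $|X[v+h]-X[v]|\le K\|h\|_*$ for all $v,h$, then $X=X[g]$ satisfies $\PP(|X-\EE X|>t)\le2e^{-t^2/(2K^2)}$.

(G2) \emph{Shifts.} The laws of $g$ and $g+h$ are within total variation distance $\|h\|_*$. Gaussian integration by parts and \eqref{eq:der} give $\EE[T\,W(f_h)]=\EE\int h\,d\nu[g]$.

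(G3) \emph{Dudley's inequality.} Let $X_a$ be a continuous process indexed by a subset of a ball of radius $u$ in $\RR^{2d}$. If $\EE e^{t(X_a-X_b)}\le e^{t^2K^2|a-b|^\alpha}$ for all real $t$, then $\PP(\sup_{a,b}|X_a-X_b|>AKu^{\alpha/2})\le Ce^{-cA^2}$ for all $A>0$.

Split $g=g^++g^-$, where $g^-$ contains the wavenumbers $|\kappa|<1/R$. By \eqref{eq:der}, \eqref{eq:en2} and (G1), the travel time $T$ between two points at distance $L$ satisfies
\begin{equation}
\|T-\EE T\|_p\le C_pL^H,\qquad \big\|T-\EE[T\,|\,g^-]\big\|_p\le C_p(LR^\alpha)^{1/2}.
\label{eq:conc}
\end{equation}

Since $F$ is bounded, $F'$ has no positive lower bound. The next lemma, proved in Appendix \ref{ap:A}, replaces one.

\begin{lemma}
\label{lem:path}
There is $c_1>0$ such that, with probability tending to one as $\ell\to\infty$, every regular curve $\gamma$ of length $\ell$ that starts at a given point satisfies
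\[
\int_\gamma\min_{|b|\le1}F'(g+b)\,|dx|\ge c_1\ell .
\]
\end{lemma}

\section{Asymptotic analysis at long range}
\label{sec:asym}
We first compare the travel times between nearby pairs of points (subsection \ref{sec:inc}) and deduce that $T$ is almost additive along a line (subsection \ref{sec:add}). This leads to the limit law (subsection \ref{sec:time}) and to the confinement of the rays (subsection \ref{sec:rays}).

\subsection{Travel time increments}
\label{sec:inc}
The estimate \eqref{eq:conc} is too weak for differences of travel times, because the modes with long wavelengths delay neighboring rays by nearly the same amount. This cancellation is evident for straight lines. For rays it is not, since we do not know that two of them sample $F'(g)$ in the same way. The following result avoids the comparison of two rays.

\begin{proposition}
\label{prop:key}
Let $|x-y|=|x'-y'|=L$ and $u=|x-x'|+|y-y'|$. For all real $t$,
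\[
\EE\exp\big(t[T(x',y')-T(x,y)]\big)\le\exp\big(Ct^2Lu^\alpha\big).
\]
\end{proposition}

\begin{proof}
Let $O$ be the rotation by the smallest angle that takes $y-x$ to $y'-x'$, and let $\Gamma v=x'+O(v-x)$. Then $T[g](x',y')=T[g\circ\Gamma](x,y)$. Since $\|O-I\|\le u/L$,
\begin{equation}
|\Gamma v-v|\le(1+\Lambda)u\qquad\mbox{for }v\in B(x,\Lambda L).
\label{eq:move}
\end{equation}
By isotropy, there is an orthogonal operator $U$ on $\fH$ with $Uk_v=k_{\Gamma v}$, and it commutes with every $\Pi_r$.

We join $g$ to $g\circ\Gamma$ by a path whose velocity is independent of its position. Write a point of the unit circle as $\zeta=e^{i\pi(1-\beta)}$, with $-1<\beta\le1$. For $0\le\theta\le1$ put
\[
a_\theta(\zeta)=e^{-i\pi\beta\theta}(\cos\pi\theta+i\beta\sin\pi\theta),\qquad
b_\theta(\zeta)=e^{-i\pi\beta\theta}\sqrt{1-\beta^2}\,\sin\pi\theta .
\]
This is a horizontal geodesic of the Hopf fibration, going from $(1,0)$ to $(\zeta,0)$. Differentiation in $\theta$ gives $(\dot a,\dot b)=\pi\sqrt{1-\beta^2}\,e^{-2i\pi\beta\theta}(-\bar b,\bar a)$, so
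\begin{equation}
|a|^2+|b|^2=1,\qquad \bar a\dot a+\bar b\dot b=0,\qquad |\dot a|^2+|\dot b|^2=\pi^2(1-\beta^2)\le\pi^2|\zeta-1| .
\label{eq:hopf}
\end{equation}
Conjugating $\zeta$ conjugates $a_\theta$ and $b_\theta$. Hence the spectral theorem defines $a_\theta(U)$ and $b_\theta(U)$ as operators on the real space $\fH$. With an independent copy $W'$ of $W$, set
\[
g_\theta(v)=W(a_\theta(U)k_v)+W'(b_\theta(U)k_v).
\]
This Gaussian field has a version that is smooth in $(\theta,v)$, with $g_0=g$ and $g_1=g\circ\Gamma$. By the second identity in \eqref{eq:hopf}, the fields $g_\theta$ and $\dot g_\theta$ are uncorrelated, hence independent. Given $g_\theta$, the right side of \eqref{eq:der} is therefore a centered Gaussian variable. With $\nu=\nu[g_\theta]$, its variance is at most
\begin{equation}
\pi^2\langle k_\nu,|U-I|k_\nu\rangle\le\pi^2\sum_r\|\Pi_rk_\nu\|\,\|\Pi_r(U-I)k_\nu\| .
\label{eq:var}
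\end{equation}

By \eqref{eq:en2}, both norms in the sum are at most $C(Lr^\alpha)^{1/2}$. We have $(U-I)k_\nu=k_{\Gamma\nu-\nu}$, where $\Gamma\nu$ is the image measure. For $r\ge u$, \eqref{eq:move} gives
\[
|\vartheta_r*(\Gamma\nu-\nu)|(a)\le Cu\,r^{-d-1}\nu(B(a,Cr)).
\]
So the first inequality in \eqref{eq:en} improves the bound on the second norm by the factor $u/r$. Because $0<\alpha<1$, the variance \eqref{eq:var} is at most
\[
CL\sum_{r\in2^{\mathbb Z}}r^\alpha\min\{1,u/r\}\le CLu^\alpha .
\]
This bound is deterministic. Integrate \eqref{eq:der} over $\theta\in[0,1]$ and apply Jensen's inequality to the exponential.
\end{proof}

\subsection{Approximate additivity}
\label{sec:add}
A detour of size $u$ on a path of range $r$ adds a length of order $u^2/r$. By Proposition \ref{prop:key}, it changes the random part of the travel time by $O((ru^\alpha)^{1/2})$. The two effects balance at $u=r^\xi$, where both are of order $r^\chi$. To make this precise, define for $|x_0-y_0|=r$
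\[
Z(x_0,y_0)=\sup_{|x-y|=r}\Big\{|T(x,y)-T(x_0,y_0)|-\frac{n_-}{16}\,\frac{|x-x_0|^2+|y-y_0|^2}{r}\Big\},
\]
and define for any pair of distinct points
\[
Y(x,y)=\sup_{|q-x|=|y-x|}\Big\{T(x,y)-T(x,q)-\frac{n_-}{4}\,\frac{|q-y|^2}{|y-x|}\Big\}.
\]

\begin{lemma}
\label{lem:Z}
Let $r=|x_0-y_0|\ge1/2$. For $t\ge1$,
\begin{equation}
\PP\big(Z(x_0,y_0)>t^2r^\chi\big)\le Ce^{-ct^{4-\alpha}}.
\label{eq:Z}
\end{equation}
If $|x-x_0|+|y-y_0|\le Ar^\xi$ and $\big||x-y|-r\big|\le Ar^\chi$, then
\begin{equation}
Y(x,y)\le2Z(x_0,y_0)+C_Ar^\chi .
\label{eq:Y}
\end{equation}
\end{lemma}

\begin{proof}
Let $u_j=2^jtr^\xi$ for $j\ge0$. Suppose that $Z>t^2r^\chi$. Then for some $j$ there is a pair with $|x-y|=r$ and $|x-x_0|+|y-y_0|\le u_j$ such that
\[
|T(x,y)-T(x_0,y_0)|>cu_j^2/r=c(2^jt)^{2-\alpha/2}(ru_j^\alpha)^{1/2}.
\]
By Proposition \ref{prop:key} and (G3), this has probability at most $C\exp(-c(2^jt)^{4-\alpha})$. Summing over $j$ proves \eqref{eq:Z}.

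Put $r'=|x-y|$. Since $Y(x,y)\le n_+r'$, we may assume in \eqref{eq:Y} that $r$ is so large that $r'\ge r/2$. For $|q-x|=r'$, let $\tilde y$ and $\tilde q$ be the radial projections of $y$ and $q$ on the sphere with center $x$ and radius $r$. They move the points by at most $Ar^\chi$. Comparing $T(x,\tilde y)$ and $T(x,\tilde q)$ with $T(x_0,y_0)$, we get
\[
T(x,y)-T(x,q)\le2Z(x_0,y_0)+C_Ar^\chi+\frac{n_-}{8}\,\frac{|\tilde q-\tilde y|^2}{r}.
\]
Finally, $|\tilde q-\tilde y|^2/r\le2|q-y|^2/r'$.
\end{proof}

\begin{proposition}
\label{prop:add}
Let $m$ be an interior point of the segment $[x,y]$. Let $a$ be a point where a ray from $x$ to $y$ meets the hyperplane through $m$ that is orthogonal to the segment. Then
\begin{equation}
\big[T(x,m)+T(m,y)-T(x,y)\big]+\frac{n_-}{2}\big[|x-a|+|a-y|-|x-y|\big]\le Y(x,m)+Y(y,m).
\label{eq:add}
\end{equation}
Both brackets are nonnegative. If $|x-y|=L\ge1$, then
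\begin{equation}
\|T(x,m)+T(m,y)-T(x,y)\|_p\le C_pL^\chi .
\label{eq:add2}
\end{equation}
The limit $\tau=\lim_{L\to\infty}\EE T(0,Le)/L\ge n_-$ exists, and
\begin{equation}
0\le\EE T(0,Le)-\tau L\le CL^\chi,\qquad L\ge1 .
\label{eq:mean}
\end{equation}
\end{proposition}

\begin{proof}
Put $r=|m-x|$. A ray from $x$ to $a$ meets the sphere with center $x$ and radius $r$ at some point $q$. The distance from $q$ to the hyperplane is $|q-m|^2/(2r)$. So $|q-a|$ is at least this large, and it is also at least $|a-x|-r$. Averaging the two bounds gives
\begin{align*}
T(x,a)&\ge T(x,q)+\frac{n_-}{4}\frac{|q-m|^2}{r}+\frac{n_-}{2}(|a-x|-r)\\
&\ge T(x,m)-Y(x,m)+\frac{n_-}{2}(|a-x|-r).
\end{align*}
Add the same inequality with $y$ in place of $x$ to obtain \eqref{eq:add}. Then \eqref{eq:add2} follows from Lemma \ref{lem:Z}, or from $Y\le n_+$ for a piece shorter than one.

The function $M(L)=\EE T(0,Le)$ is subadditive and Lipschitz, so $M(L)/L$ tends to its infimum $\tau$. By \eqref{eq:add2}, $M(L)/L-M(2L)/(2L)\le CL^{\chi-1}$. Summing this over the ranges $2^jL$ gives \eqref{eq:mean}.
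\end{proof}

\subsection{The random travel time}
\label{sec:time}
The defect of additivity, of order $L^\chi$, is smaller than the scale $L^H$ in \eqref{eq:conc}. The first arrival time therefore behaves like an additive functional of the medium. This gives the following result, proved in Appendix \ref{ap:B}. We write $\int_{[0,x]}g$ for the integral along the segment with respect to arc length.

\begin{theorem}
\label{thm:time}
There are constants $\lambda,\eps>0$ such that, for all $p<\infty$ and $|x|\ge1$,
\begin{equation}
\Big\|T(0,x)-\tau|x|-\lambda\int_{[0,x]}g\Big\|_p\le C_p|x|^{H-2\eps}.
\label{eq:main}
\end{equation}
Almost surely, the same difference is $O(|x|^{H-\eps})$ as $|x|\to\infty$, uniformly in the direction. As $L\to\infty$,
\begin{equation}
\frac{T(0,Lze)-\tau Lz}{L^H}\to\lambda C_HW^H(z)
\label{eq:fbm}
\end{equation}
in distribution in $C([0,1])$. Here $W^H$ is a standard fractional Brownian motion, and
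\[
C_H^2=s(0)\int_{\RR^d}\frac{4\sin^2(\kappa\cdot e/2)}{(\kappa\cdot e)^2}\,|\kappa|^{1-\alpha-d}\,d\kappa,\qquad
\lambda=\lim_{L\to\infty}\frac1L\,\EE\int_{\gamma_L}F'(g)\,|dx|,
\]
where $\gamma_L$ is the selected ray from $0$ to $Le$.
\end{theorem}

Thus the fluctuations are Gaussian and are given by a straight line integral of $g$, although the medium is not Gaussian and the rays are not straight. The bending of the rays enters at this order only through the two constants $\tau$ and $\lambda$.

\subsection{Confinement of the rays}
\label{sec:rays}
Let $D_{x,y}(\ell)$ be the largest distance to the segment $[x,y]$ among the points of $B(x,\ell)$ that lie on a ray from $x$ to $y$. For $\ell=\Lambda|x-y|$ this is the largest deviation of the entire ray. The next theorem is proved in Appendix \ref{ap:C}, by applying \eqref{eq:add} on dyadic scales.

\begin{theorem}
\label{thm:upper}
For all $|x-y|\ge1$, $\ell\ge1$ and $t\ge1$,
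\[
\PP\big(D_{x,y}(\ell)>t\ell^\xi\big)\le Ce^{-ct^{4-\alpha}}.
\]
\end{theorem}

The bound does not depend on $|x-y|$. Near a receiver, the ray is confined in the same way however distant the source is.

\section{Application of the asymptotic analysis}
\label{sec:app}
We now remove the common random delay, by taking differences of arrival times. We obtain the size of the front distortions (subsection \ref{sec:front}) and then show that Theorem \ref{thm:upper} and the estimate \eqref{eq:mean} are sharp (subsections \ref{sec:lower} and \ref{sec:shift}).

\subsection{The distortion of the front}
\label{sec:front}

\begin{theorem}
\label{thm:front}
Let $|q|=|q'|=L$ and $u=|q-q'|\ge1$. For all $p<\infty$,
\begin{equation}
\|T(0,q')-T(0,q)\|_p\le C_p\min\big\{(Lu^\alpha)^{1/2},\,u^{(2+\alpha)/3}\big\}.
\label{eq:front}
\end{equation}
There are $u_0,\eps_0>0$ such that, for $u_0\le u\le\eps_0L$,
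\begin{equation}
\|T(0,q')-T(0,q)\|_2\ge c\min\big\{(Lu^\alpha)^{1/2},\,u^{(2+\alpha)/3}\big\}.
\label{eq:front2}
\end{equation}
\end{theorem}

The two expressions in the minimum coincide at $u=L^\xi$, and $(2+\alpha)/3=\chi/\xi$.

The lower bounds use a test function. Take coordinates $x=(x_\perp,z)$ with $z=x\cdot e$, and let $x_1=x\cdot e_1$ be the first component of $x_\perp$. Fix a Schwartz function $\phi\ge0$ with compactly supported Fourier transform and with $\phi\ge1$ on $B(0,2)$. For large $u$ and $\ell\ge u$, put
\begin{equation}
h(x)=\frac{x_1}{u}\,\phi\Big(\frac{x_\perp}{u},\frac z\ell\Big),\qquad q_\pm=\pm\frac u2e_1 .
\label{eq:h}
\end{equation}
By \eqref{eq:CM}, $\|h\|_*\le C(\ell u^{-\alpha})^{1/2}$.

\begin{lemma}
\label{lem:resp}
There are $u_0,\eps_0>0$ with the following property. Let $u_0\le u\le\eps_0L$ and $\ell=\eps_0\min\{L,u^{1/\xi}\}$. If $|o_\perp|\le u$ and $|o\cdot e|\ge L/2$, then
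\[
\EE\big[(T(o,q_+)-T(o,q_-))\,W(f_h)\big]\ge c\ell .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the ray from $q_+$ to $o$ and $\nu$ its measure. By (G2), it suffices to show that $\EE\int h\,d\nu\ge c\ell$. The same argument with $x_1$ reversed treats $q_-$. We choose a large $K$, then a small $\eps_0$, and then $u_0$ so large that $\ell\ge u$.

Since $|h(x)|\le C(1+|x-q_+|/\ell)^{-2}$, regularity gives $\int|h|\,d\nu\le C\ell$. It also shows that the part of $\gamma$ outside $B(q_+,K\ell)$ contributes at most $C\ell/K$.

By Theorem \ref{thm:upper}, the event $D_{q_+,o}(K\ell)\le u/8$ fails with probability at most $C\exp(-c(K\eps_0)^{-3})$. Within $B(q_+,K\ell)$, the segment $[q_+,o]$ moves transversally by at most $3K\eps_0u\le u/8$. So on this event $h\ge0$ on $\gamma\cap B(q_+,K\ell)$, and $h\ge1/4$ on the initial arc of $\gamma$ of length $\ell$. By Lemma \ref{lem:path}, this arc has $\nu$-mass at least $c_1\ell$ with probability at least $3/4$. Therefore
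\[
\EE\int h\,d\nu\ge\ell\Big(\frac{c_1}{8}-\frac CK-Ce^{-c(K\eps_0)^{-3}}\Big)\ge c\ell .
\]
\end{proof}

\emph{Proof of Theorem \ref{thm:front}.}
For \eqref{eq:front2}, move the origin to the midpoint of $q$ and $q'$ and rotate so that these points become $q_\pm$ and the source lies on the $z$ axis. Lemma \ref{lem:resp} and the Cauchy--Schwarz inequality give the lower bound $c\ell/\|h\|_*\ge c(\ell u^\alpha)^{1/2}$, which is \eqref{eq:front2}.

For \eqref{eq:front}, put $\ell=u^{1/\xi}$. If $\ell\ge L$, apply Proposition \ref{prop:key}. Otherwise let $a$ be a point on a ray from $q$ to $0$ with $|a-q|=\ell$. Then
\[
T(0,q')-T(0,q)\le T(a,q')-T(a,q).
\]
Let $a_0$ be the point of $[q,0]$ at distance $\ell$ from $q$, and let $D=D_{q,0}(\ell)$, so that $|a-a_0|\le2D$. Since $(q'-q)\cdot(a_0-q)=\ell u^2/(2L)$, we have
\[
\big||a-q'|-\ell\big|\le(2u^2+4uD)/\ell .
\]
Project $q'$ radially on the sphere with center $a$ and radius $\ell$. The projection lies within $2u$ of $q$. The definition of $Z$ now gives
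\[
T(a,q')-T(a,q)\le2Z(a_0,q)+C(D^2+u^2)/\ell .
\]
By \eqref{eq:Z} and Theorem \ref{thm:upper}, the right side has $L^p$ norm at most $C_p\ell^\chi=C_pu^{\chi/\xi}$. Exchanging $q$ and $q'$ completes the proof. \quad$\Box$

\subsection{The wandering of the rays}
\label{sec:lower}
Rays that stayed in thin tubes would collect larger time differences than \eqref{eq:front} allows. This leads to the converse of Theorem \ref{thm:upper}.

\begin{theorem}
\label{thm:lower}
Let $P(L,\delta)$ be the probability that some ray from $0$ to $Le$ stays within distance $\delta L^\xi$ of the segment $[0,Le]$. Then
\[
\lim_{\delta\to0}\ \limsup_{L\to\infty}P(L,\delta)=0 .
\]
\end{theorem}

\begin{proof}
Put $w=\delta L^\xi$ and $\Sigma=(Lw^\alpha)^{1/2}$. For $|q|=L$, let $T^w(q)$ be the least travel time from $0$ to $q$ within the closed $w$-neighborhood of $[0,q]$, which is a convex tube. The event $A_q=\{T^w(q)=T(0,q)\}$ has probability $P(L,\delta)$.

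Let $K\ge8$ be a large constant. Choose $N$ points on the sphere of radius $L$ with mutual distances between $Kw$ and $KNw$. The Cauchy--Schwarz inequality for the number of events $A_q$ that occur gives
\begin{equation}
P(L,\delta)^2\le\frac1N+\max_{q\ne q'}\PP(A_q\cap A_{q'}).
\label{eq:pairs}
\end{equation}
Fix a pair, and take coordinates in which it becomes $q_\pm$ and the source lies on the $z$ axis. Use \eqref{eq:h} with $u=|q_+-q_-|$ and $\ell=L/4$. Let $G$ be the event that the conclusion of Lemma \ref{lem:path} holds at both $q_+$ and $q_-$.

In the tube of $q_+$ we have $x_1\ge-w$, so $h\ge-C/K$. In the part of this tube within $B(q_+,\ell)$ we have $h\ge1/4$. On $G$, formula \eqref{eq:der} therefore gives, for almost every $|\theta|\le1/\|h\|_\infty$,
\[
\frac{d}{d\theta}T^w(q_+)[g+\theta h]\ge\frac{c_1L}{16}-\frac{CL}{K}\ge cL .
\]
The derivative for $q_-$ is at most $-cL$.

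Write $g=g'+\zeta h/\|h\|_*$, where $\zeta=W(f_h)/\|h\|_*$ is standard normal and independent of $g'$. Fix $g'$, and consider $\Delta^w=T^w(q_+)-T^w(q_-)$ as a function of $\zeta$. Around each $\zeta$ for which $G$ holds, it increases at a rate of at least $cL/\|h\|_*\ge c\Sigma$. It does so on an interval of radius $\|h\|_*/\|h\|_\infty\ge(\EE g(0)^2)^{-1/2}$. So the set of $\zeta$ for which $G$ holds and $|\Delta^w|\le\eta\Sigma$ meets each interval of this fixed length in a set of diameter at most $C\eta$. Hence
\[
\PP(|\Delta^w|\le\eta\Sigma)\le C\eta+\PP(G^c).
\]

On $A_{q_+}\cap A_{q_-}$, the variable $\Delta^w$ equals the difference of the unrestricted times. By \eqref{eq:front}, that difference exceeds $\eta\Sigma$ in absolute value with probability at most
\[
C(KNw)^{\chi/\xi}/(\eta\Sigma)=C_N\,\delta^{(4-\alpha)/6}/\eta .
\]
Insert both bounds in \eqref{eq:pairs}. Let $L\to\infty$, then $\delta\to0$, and finally $\eta\to0$ and $N\to\infty$.
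\end{proof}

\subsection{The velocity shift}
\label{sec:shift}
The apparent mean slowness $\EE T(0,Le)/L$ approaches its limit at the following exact rate.

\begin{theorem}
\label{thm:mean}
For all large $L$,
\[
cL^\chi\le\EE T(0,Le)-\tau L\le CL^\chi .
\]
In particular, $\tau<\EE\,n(0)$.
\end{theorem}

\begin{proof}
The upper bound is \eqref{eq:mean}. Let $u=\delta L^\xi$ with $\delta\le1$, and put
\[
o_\pm=q_-\pm Le,\qquad \Phi(q)=T(o_-,q)+T(q,o_+),\qquad \Delta=\Phi(q_+)-\Phi(q_-).
\]
The point $q_+$ is within $u^2/L$ of the spheres of radius $L$ centered at $o_\pm$, and $u^2/L\le u^{\chi/\xi}$. So isotropy and \eqref{eq:front} give
\[
|\EE\Delta|\le Cu^2/L,\qquad \|\Delta\|_2\le Cu^{\chi/\xi}.
\]
Lemma \ref{lem:resp}, applied to both $o_+$ and $o_-$, and H\"older's inequality give $\|\Delta\|_{4/3}\ge cu^{\chi/\xi}$. Thus $\EE|\Delta|\ge\|\Delta\|_{4/3}^2/\|\Delta\|_2\ge cu^{\chi/\xi}$.

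Since $T(o_-,o_+)\le\min\{\Phi(q_-),\Phi(q_+)\}$, we obtain
\[
2\,\EE T(0,Le)-\EE T(0,2Le)\ge\tfrac12\big(\EE|\Delta|-\EE\Delta\big)\ge(c\delta^{\chi/\xi}-C\delta^2)L^\chi .
\]
Fix a small $\delta$ and use $\EE T(0,2Le)\ge2\tau L$. The last assertion follows because the straight path gives $\EE T(0,Le)\le L\,\EE\,n(0)$.
\end{proof}

\section{Comparison with the paraxial theory}
\label{sec:comp}
In \cite{BGS} the range is of order $\epsilon^{-2}$ inner scales and the fluctuations have amplitude $\epsilon^3$, with $\epsilon\to0$. That theory describes the whole wave field. Our results concern only the first arrival, but they hold at fixed amplitude and arbitrarily long range.

The fractional Brownian law of \cite{BGS} survives with the same Hurst index, and only its constants change. On a straight line the drift is $\EE F(g)$ and the amplitude is proportional to the first Hermite coefficient $\EE F'(g)$. For the first arrival, the drift is the strictly smaller constant $\tau$, and the coefficient is $\lambda$. The almost sure part of Theorem \ref{thm:time} also justifies straight ray tomography in these media. Up to a smaller error, the travel time residuals are line integrals of $\lambda g$.

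The Brownian field that drives the It\^o--Schr\"odinger equation of \cite{BGS} has mean square increments of order $Lu^\alpha$, at range $L$ and offset $u$ larger than the inner scale. Theorem \ref{thm:front} shows that the first arrival obeys this law for $u\ge L^\xi$, but not for $u\ll L^\xi$. At such offsets the distortion is of order $u^{(2+\alpha)/3}$, whatever the range. Across a fixed aperture, the mean square distortion of the front thus stays bounded as the source recedes, while the straight ray formula predicts linear growth.

The KPZ relation asserts that the standard deviation of $T$ grows like $L^{2\xi-1}$. Here it grows like $L^H$, and $H>2\xi-1$. The exponent $2\xi-1$ governs instead the front distortion at offset $L^\xi$ and the correction to the mean. The two fluctuation exponents reflect the two scales of randomization found in \cite{BGS}. For example, $\alpha=2/3$ gives $H=5/6$, $\xi=9/10$ and $\chi=4/5$, in every dimension.

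\section{Summary}
\label{sec:sum}
We have described the first arrival of a wave in a fixed isotropic medium with a non-integrable power law covariance. The arrival time converges to a fractional Brownian motion. The wandering of the rays, the distortion of the front and the velocity shift are determined up to constants. The exponents depend on neither the dimension nor the strength of the fluctuations.

Isotropy and the condition $0<\alpha<1$ are essential in Proposition \ref{prop:key}. The monotonicity of $F$ is used only for the lower bounds and for $\lambda>0$. We have not identified a limit law for the front on the scale $L^\xi$, and the results do not address the amplitude carried by the first arrival.

\appendix

\section{Proof of Lemma \ref{lem:path}}
\label{ap:A}
Let $X$ be the supremum of $\int_\gamma|g|\,|dx|$ over the curves in the lemma. Write $g=\sum_rg_r$, with $g_r(x)=W(\Pi_rk_x)$, and tile space by cubes $Q$ of side $r$. Each curve is covered by a connected family of at most $m=C(1+\ell/r)$ cubes that contains the starting point. There are at most $e^{Cm}$ such families.

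Fix a family. The derivatives of $g_r$ of order $j$ have standard deviation at most $C_jr^{-j}\sigma_r$. By Sobolev embedding, $\sum_Q\sup_Q|g_r|$ has mean at most $C\sigma_rm$. It is the supremum of the Gaussian variables $\sum_Q\pm g_r(x_Q)$, $x_Q\in Q$, whose variances are at most $C\sigma_r^2m$ by \eqref{eq:en}. By (G1) and a union bound, its maximum over all families also has mean at most $C\sigma_rm$.

A regular curve has length at most $C\min\{r,\ell\}$ in each cube. Hence $\EE X\le C\ell\sum_r\sigma_r\le C\ell$. By \eqref{eq:en2} and (G1), $X$ fluctuates on the scale $\ell^H=o(\ell)$. So there is a constant $M$ such that $X\le M\ell$ with probability tending to one. On this event, $|g|\le2M$ on at least half of each curve. Take $c_1=\frac12\min_{|v|\le2M+1}F'(v)$. \quad$\Box$

\section{Proof of Theorem \ref{thm:time}}
\label{ap:B}
Put $I(z)=\int_0^zg(z'e)\,dz'$. Rescaling $\kappa$ in \eqref{eq:S} and using dominated convergence, we get
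\begin{equation}
\EE I(z)^2\le Cz^{2H},\qquad z^{-2H}\EE I(z)^2\to C_H^2\quad\mbox{as }z\to\infty .
\label{eq:I}
\end{equation}

Fix $0<\eta<(H-\chi)/5$. Let $L$ be a large power of two, let $z\in[L,2L]$, and set
\[
\ell=L^{1-5\eta},\qquad r=L^{1-3\eta},\qquad R=L^{1-\eta}.
\]
Write $X\approx X'$ if $X-X'$ is a deterministic quantity plus a term whose $L^p$ norm is at most $C_pL^{H-2\eps}$ for every $p$. Here $\eps>0$ is small and depends only on $\alpha$ and $\eta$.

\emph{Reduction to blocks.} Cut $[0,ze]$ into $N\le2L^{5\eta}$ segments of length $\ell$ and one shorter segment. Let $x_i$ be the initial points of the full segments and $T_i$ the travel times between their endpoints. Apply \eqref{eq:add2} at most $N$ times, and apply \eqref{eq:conc} to the shorter segment. This gives $T(0,ze)\approx\sum_iT_i$.

Split $g=g^++g^-$ at the wavenumber $1/R$. By \eqref{eq:conc}, and because conditional expectation contracts $L^p$,
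\begin{equation}
T(0,ze)\approx\EE[T(0,ze)\,|\,g^-]\approx\sum_i\Psi_i(g^-),\qquad \Psi_i(v)=\EE\,T_i[g^++v].
\label{eq:blocks}
\end{equation}
For any field, the rays of block $i$ stay in $B_i=B(x_i,\Lambda\ell)$. Therefore
\begin{equation}
|\Psi_i(v)-\Psi_i(v')|\le C\ell\sup_{B_i}|v-v'| .
\label{eq:lip}
\end{equation}

\emph{Linearization.} Fix a real Schwartz function $\psi$ with $\psi(0)=1$ and with Fourier transform supported in $1\le|\kappa|\le2$. Put $\psi_i=\psi((\cdot-x_i)/r)$. Since $r<R$, this is a Cameron--Martin function for $g^+$, and its norm is at most $Cr^{(1-\alpha)/2}$ by \eqref{eq:CM}.

By stationarity, $f(t)=\Psi_i(t\psi_i)$ does not depend on $i$. By \eqref{eq:der},
\[
f(t)-f(0)=\int_0^t\EE\,\mathcal M[g^++t'\psi_i]\,dt',\qquad \mathcal M[v]=\int\psi_i\,d\nu[v].
\]
The functional $\mathcal M$ is bounded by $C\ell$. The total variation bound in (G2), applied to $g^+$, thus gives a number $\lambda_L$ with $|\lambda_L|\le C$ and
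\begin{equation}
|f(t)-f(0)-\lambda_L\ell t|\le C\ell\,t^2r^{(1-\alpha)/2}\qquad\mbox{for all }t .
\label{eq:lin}
\end{equation}
This number does not depend on $z\in[L,2L]$.

Let $\sigma=R^{-(1-\alpha)/2}$. We have $\|g^-(x_i)\|_p\le C_p\sigma$, and the oscillation of $g^-$ on $B_i$ has $L^p$ norm at most $C_p\sigma\ell/R$. Also $|\psi_i-1|\le C\ell/r$ on $B_i$. Use \eqref{eq:lip} with $v=g^-$ and $v'=g^-(x_i)\psi_i$, and then \eqref{eq:lin} with $t=g^-(x_i)$. We obtain
\[
\Big\|\Psi_i(g^-)-f(0)-\lambda_L\int_{[x_i,x_i+\ell e]}g^-\Big\|_p\le C_p\ell\sigma\Big[\frac\ell r+\Big(\frac rR\Big)^{(1-\alpha)/2}\Big].
\]
The sum of these errors over $i$ is at most $C_pL^{H-\eta(1-\alpha)/2}$. The integral of $g^+$ over the full blocks has norm $O((LR^\alpha)^{1/2})$ by \eqref{eq:en2}, and that of $g$ over the shorter segment has norm $O(\ell^H)$. So \eqref{eq:blocks} becomes $T(0,ze)\approx\lambda_LI(z)$. Taking expectations and using \eqref{eq:mean} identifies the deterministic part:
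\[
\|T(0,ze)-\tau z-\lambda_LI(z)\|_p\le C_pL^{H-2\eps},\qquad L\le z\le2L .
\]
At $z=2L$ this holds with both $\lambda_L$ and $\lambda_{2L}$. By \eqref{eq:I}, $|\lambda_L-\lambda_{2L}|\le CL^{-2\eps}$. Hence $\lambda_L=\lambda+O(L^{-2\eps})$ for some $\lambda$, and \eqref{eq:main} follows by isotropy.

\emph{The constant $\lambda$.} Let $h=\psi(\cdot/L^{1+\eps})$. Then $h=1+O(L^{-\eps})$ on $B(0,\Lambda L)$, and $\|h\|_*\le CL^{(1+\eps)(1-H)}$. Multiply the difference in \eqref{eq:main}, for $x=Le$, by $W(f_h)$ and take the expectation. By (G2),
\[
\Big|\EE\int h\,d\nu[g]-\lambda\int_0^Lh(ze)\,dz\Big|\le CL^{H-2\eps}\|h\|_*=o(L).
\]
This proves the formula for $\lambda$, and Lemma \ref{lem:path} gives $\lambda\ge c_1$.

\emph{Almost sure and functional limits.} On $B(0,2^j)$, the suprema of $|g|$ and $|\nabla g|$ are almost surely $O(\sqrt j)$. So for large $j$ the difference in \eqref{eq:main} is $4^j$-Lipschitz in $x$ on this ball. Apply \eqref{eq:main} with a large $p$ on a $4^{-j}$-net, which has $O(2^{3jd})$ points. The Borel--Cantelli lemma gives the almost sure bound.

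The Gaussian process $L^{-H}I(Lz)$ has stationary increments. By \eqref{eq:I}, it is tight in $C([0,1])$ and converges to $C_HW^H$. Together with the almost sure bound, this proves \eqref{eq:fbm}. \quad$\Box$

\section{Proof of Theorem \ref{thm:upper}}
\label{ap:C}
Let ${\rm dev}(x,y)$ be the largest distance from the midpoint $m$ of $[x,y]$ to a point where a ray from $x$ to $y$ meets the bisecting hyperplane. It is at most $C|x-y|$, so \eqref{eq:add} gives
\[
{\rm dev}(x,y)^2\le C|x-y|\,\big(Y(x,m)+Y(y,m)\big).
\]
For $r=|x_0-y_0|\ge1$, define the \emph{cell} of $(x_0,y_0)$ as the set of pairs with $|x-x_0|+|y-y_0|\le r^\xi$ and $\big||x-y|-r\big|\le r^\chi$. Lemma \ref{lem:Z}, applied to the two halves of $[x_0,y_0]$, gives
\begin{equation}
\PP\big({\rm dev}(x,y)>tr^\xi\mbox{ for some pair in the cell}\big)\le Ce^{-ct^{4-\alpha}}.
\label{eq:cell}
\end{equation}

Now take $x=0$ and $L=|y|$. We may assume that $\ell\le\Lambda L$ and that $t$ is large. It suffices to prove the estimate with $Ct\ell^\xi$ in place of $t\ell^\xi$. Put $r_i=2^{-i}L$. Let $J$ be the largest integer $i\ge0$ with $r_i>\Lambda\ell$, or $J=0$ if there is none. Then $c\ell\le r_J\le C\ell$. Set
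\[
t_i=t(1+|i-J|),
\]
and let $i_*$ be the first $i\ge0$ with $t_ir_i^\xi>r_i$. If $i_*\le J$, then $\ell\le Ct\ell^\xi$, and there is nothing to prove because $D_{0,y}(\ell)\le\ell$. So assume $i_*>J$.

\emph{Subdivision.} Given a ray, put $a_0=0$ and $a_1=y$. Suppose that $a_v$ and $a_{v'}$ have been chosen for a dyadic interval $[v,v']$ of length $2^{-i}$. Let $a_{(v+v')/2}$ be a point where the arc between them meets their bisecting hyperplane. For $i\le J$ we use only the interval $[0,2^{-i}]$. For $i>J$ we use all the dyadic subintervals of $[0,2^{-J}]$.

The pairs at level $i$ have length at least $r_i$. If $J>0$, then $T(0,a_{2^{-J}})\ge n_-r_J>n_+\ell$. So in all cases the part of the ray in $B(0,\ell)$ lies on the arc from $0$ to $a_{2^{-J}}$.

Suppose that ${\rm dev}\le t_jr_j^\xi$ for all the pairs at all levels $j<i$. At level $j$, a pair of length $b$ is split into two pairs of length at most $b/2+t_j^2r_j^\chi$. Since $t_j\le t_i(1+i-j)$ and $\chi<1$, the lengths at level $i$ lie between $r_i$ and
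\begin{equation}
r_i+\sum_{j<i}2^{j+1-i}t_j^2r_j^\chi\le r_i+Ct_i^2r_i^\chi .
\label{eq:len}
\end{equation}
Likewise, since $\xi<1$, the endpoints at level $i$ satisfy
\begin{equation}
|a_v-vy|\le\sum_{j<i}2^{j+1-i}t_jr_j^\xi\le Ct_ir_i^\xi\quad(i\le J),\qquad
|a_v-vy|\le Ctr_J^\xi\quad(i>J).
\label{eq:pos}
\end{equation}

\emph{Union bound.} For $i<i_*$ we have $r_i\ge1$ and $t_i^2r_i^\chi\le r_i$, so the lengths in \eqref{eq:len} are comparable to $r_i$. The pairs allowed at level $i$ by \eqref{eq:len} and \eqref{eq:pos} form a deterministic set. It is covered by at most $C(t2^{|i-J|})^C$ cells. By \eqref{eq:cell}, all these pairs have ${\rm dev}\le t_ir_i^\xi$, at all levels $i<i_*$, except on an event of probability at most
\[
\sum_iC\big(t2^{|i-J|}\big)^C\exp\big(-ct^{4-\alpha}(1+|i-J|)\big)\le Ce^{-c't^{4-\alpha}}.
\]
Outside this event, induction shows that \eqref{eq:len} and \eqref{eq:pos} hold up to level $i_*$, for every ray. The pairs at level $i_*$ have length at most $Cr_{i_*}\le Ct_{i_*}r_{i_*}^\xi\le Ctr_J^\xi$. Each arc between such a pair stays within $\Lambda$ times this distance of its endpoints. With \eqref{eq:pos}, this gives $D_{0,y}(\ell)\le Ct\ell^\xi$. \quad$\Box$

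\end{document}
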